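\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{The HD$0$L $\omega$-equivalence problem in exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit bound for the position of the first difference between two morphic sequences. The morphisms are arbitrary: they may be non-primitive, erasing, or of polynomial growth. It follows that the HD$0$L $\omega$-equivalence problem is decidable in exponential time. For alphabets of fixed size the time is $L^{O(\log\log L)}$, where $L$ bounds the lengths of the images of the letters.
\end{abstract}

\maketitle

\section{Introduction}

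\subsection{Some words about long common prefixes}

Keep every other letter of the Fibonacci sequence. By a computer search, Zantema \cite{Za} found a substitution on five letters and a coding which reproduce the first million letters of the result. He then needed a separate argument to prove that the two sequences are equal. For periodic sequences no such argument is needed, since the theorem of Fine and Wilf says how many letters have to be compared. We prove a theorem of this kind for all morphic sequences.

\subsection{The HD$0$L $\omega$-equivalence problem}

The problem is the following.

\begin{center}
Given two morphic sequences $x$ and $y$, decide whether $x=y$.
\end{center}

Culik and Harju \cite{CH} solved it for fixed points of morphisms (see also \cite{Ho}). Durand \cite{D12} solved it for primitive morphisms, using the return words and derived sequences suggested by Rauzy. The companion problem of ultimate periodicity was settled in \cite{D13,Mi}. The general equality problem is recorded as open in \cite[Section 10.4]{DL} and in \cite{Za}. We give an algorithm for it together with a bound on its complexity. Logarithms are in base $2$.

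\begin{theo}\label{main}
There is an absolute constant $C$ with the following property. Let $x$ and $y$ be morphic sequences given by substitutions having at most $d$ letters in total. Suppose that all the morphisms involved map letters to words of length at most $L$, where $L\ge4$. Put
$$K=L^{\,d^{C}\log\log L}.$$
\begin{enumerate}
\item If $x$ and $y$ have the same prefix of length $2^K$, then $x=y$.
\item The equality $x=y$ can be decided in time $K^{O(1)}$.
\end{enumerate}
In particular, the HD$0$L $\omega$-equivalence problem belongs to {\rm EXPTIME}.
\end{theo}

The proof has two parts. In Section \ref{s:id} we show that an identity between iterated images of words holds forever once it has held for a number of steps which we bound explicitly. The encoding of words by polynomials used there, combined with results on zeros of recurrences, goes back to the work of Ruohonen on D$0$L sequences \cite{Ru}. Used alone, it would cost us one more exponential. To avoid this we show that a certain determinant is computed by a narrow branching program, and we adapt the basis isolation method of Agrawal, Gurjar, Korwar and Saxena \cite{AGKS}.

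In Section \ref{s:eq} we show that a long common prefix produces such an identity. It comes either from a return word or from the first occurrence of a maximal periodic factor. The link between bounded letters and periodic factors is due to Pansiot \cite{Pa}. The fact that first occurrences cross the boundaries of blocks is familiar in grammar compression \cite{Ry}.

\subsection{Some definitions}

\subsubsection{Words}
Positions start at $0$, and $x[i,j)=x_i\cdots x_{j-1}$. For $\pi\ge1$, a {\em break} of a word is an occurrence of a factor of length $\pi+1$ whose first and last letters differ. Breaks are ordered by their starting positions. A word without breaks is {\em $\pi$-periodic}.

\subsubsection{Presentations}
A {\em presentation} of $x$ consists of morphisms $\sigma:A^*\to A^*$ and $\phi:A^*\to\Sigma^*$, and of a letter $a$ such that $\sigma(a)$ begins with $a$ and $\phi\sigma^k(a)$ converges to the infinite sequence $x$. We put $\sigma_k=\phi\sigma^k$ and $U=\sigma^\omega(a)$, so that $x=\sigma_k(U)$ for all $k$. The words $\sigma_k(c)$, $c\in A$, are the {\em blocks of level $k$}. The positions $|\sigma_k(u)|$, where $u$ is a prefix of $U$, are the {\em cuts} of level $k$. The entry $(c',c)$ of the matrix $M_\sigma$ counts the occurrences of $c'$ in $\sigma(c)$.

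For $y$ we use $B$, $\tau$, $\psi$, $b$, $\tau_l=\psi\tau^l$ and $V=\tau^\omega(b)$. We have $\#A+\#B\le d$.

We delete the letters which do not occur in $U$, and those whose blocks are all empty. This changes no other block. Every letter $c$ now occurs in $\sigma^d(a)$ and has a non-empty block of level less than $d$. We do the same for $\tau$.

\subsubsection{Sizes}
A number is {\em small} if it is at most $L^{d^{O(1)}}$, and {\em moderate} if it is at most $L^{d^{O(1)}\log\log L}$, with absolute implied constants. Both classes are closed under sums, products and $d^{O(1)}$-th powers. A word is small if its length is. The letter $s$ denotes a small number which may change from line to line, and $X\asymp Y$ means $1/s\le X/Y\le s$. A level is {\em large} if it exceeds a suitable moderate threshold, which depends only on bounds fixed before it.

\section{Substitutions, growth and periodic factors}

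\subsection{Useful results on algebraic numbers}

Let $H$ be the absolute multiplicative Weil height. Sums, products and quotients of $d^{O(1)}$ numbers of small height have small height. By Liouville's inequality, a non-zero number of small height and of degree $d^{O(1)}$ has modulus $\asymp1$.

Let $M$ be $M_\sigma$ or $M_\tau$. A non-zero eigenvalue $\alpha$ of $M$ is an algebraic integer, so $H(\alpha)$ is at most the spectral radius of $M$, which is at most $L$. The spectral projector $\Pi_\alpha$ is the residue of $(X-M)^{-1}$ at $\alpha$. Hence its entries lie in $\Q(\alpha)$ and have small height. The same holds for the nilpotent matrix $\cN_\alpha=\ln(M/\alpha)\Pi_\alpha$. For $j\in\Z$ we have
\begin{equation}\label{spec}
M^j\Pi_\alpha=\alpha^j\exp(j\cN_\alpha)\Pi_\alpha,\qquad \|M^j\Pi_\alpha\|\le s(|j|+1)^d|\alpha|^j .
\end{equation}
The eigenvalue $0$ plays no role in $M^j$ for $j\ge d$.

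\begin{theo}\label{cited}
\begin{enumerate}
\item {\rm (Schlickewei and Schmidt \cite{SS})} Consider a non-zero linear recurrence of order $t$ whose characteristic roots are non-zero and lie in a number field of degree $D$. If no quotient of two distinct roots is a root of unity, it has at most $(2t)^{35t^3}D^{6t^2}$ zeros.
\item {\rm (Dobrowolski \cite{Do}, in a weak form)} There is an absolute constant $c>0$ such that $\log H(\vartheta)\ge c/D^2$ for every non-zero algebraic integer $\vartheta$ of degree at most $D$ which is not a root of unity.
\end{enumerate}
\end{theo}

Put $N=(2d^4)!$.

\begin{coro}\label{zeros}
Let $p,q$ be multiples of $N$. Consider an exponential polynomial in $j$ of order at most $d+2$, with roots among $1$, the $\alpha^p$ and the $\alpha'^q$, where $\alpha$ and $\alpha'$ are non-zero eigenvalues of $M_\sigma$ and $M_\tau$. It vanishes identically or has at most $Z$ zeros, where $Z=2^{d^{O(1)}}$.
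\end{coro}

\begin{proof}
The roots lie in a field of degree at most $d!$. A quotient of two of them is the $N$-th power of a number of degree at most $d^2$. If this number is a root of unity, its order is at most $2d^4$, so the quotient is $1$.
\end{proof}

\subsection{Growth of the blocks}

Put $P_0=(4d)!$, $P_1=d!\,P_0$ and $P=d!\,P_1$. A {\em class} is a residue class of levels modulo one of these numbers.

\begin{lemma}\label{growth}
Fix a letter $c$ and a class modulo $P_0$, and let $k\ge d$ run through this class.
\begin{enumerate}
\item The word $\sigma_k(c)$ is a scattered subword of $\sigma_{k+P_0}(c)$.
\item Either $\sigma_k(c)$ is always empty, or for $k\ge s$
$$|\sigma_k(c)|=\Gamma k^{e_c}\lambda_c^k\,(1+O(s/k)),$$
where $\Gamma\asymp1$, $0\le e_c<d$, and $\lambda_c\geq 1$ is an eigenvalue of $M_\sigma$.
\item If $\lambda_c=1$, then $|\sigma_k(c)|$ is a polynomial in $k$ with coefficients of small height. Otherwise $\lambda_c\ge2^{1/d}$. Distinct values of $\lambda_c$ differ by a factor at least $1+1/s$.
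\end{enumerate}
\end{lemma}

\begin{proof}
(1) The letters of $\sigma^k(c)$ correspond to the paths of length $k$ from $c$ in the graph of $\sigma$, ordered lexicographically. In each path, repeat the first cycle to be completed until the length has increased by $P_0$. This preserves the endpoints and the strict order.

(2), (3) The irreducible diagonal blocks of $M_\sigma^{P_0}$ are primitive or zero. Keep only the letters which lie on a path of $M_\sigma^{P_0}$ from $c$ to a letter with non-empty blocks on the class. If a primitive block remains, the Perron--Frobenius theorem gives
$$|\sigma_k(c)|=R(k)\lambda_c^k+\text{terms with roots of smaller modulus}.$$
Here $R\in\Q(\lambda_c)[k]$ is non-zero and $\lambda_c$ is the spectral radius of an irreducible block of $M_\sigma$. If $\lambda_c=1$ there are no other terms, because a non-zero algebraic integer has a conjugate of modulus at least $1$. If $\lambda_c>1$, that block is not a cycle. Then at least two paths of length $d$ start from each of its vertices, so $\lambda_c^d\ge2$.

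By \eqref{spec}, each coefficient of $R$ is a sum of at most $d$ terms, each the product of a root of unity and a number of small height. Liouville's inequality applies to these coefficients, and also to $\lambda_c^2-|\alpha|^2$ for every eigenvalue $\alpha$. The estimates follow.
\end{proof}

We call $(\lambda_c,e_c)$ the {\em type} of $c$ on the class, and order types lexicographically. Since $|\sigma_k(a)|$ is non-decreasing, $a$ has the same type $(\lambda,e)$ on all classes. No letter has a greater type. We write $(\mu,e')$ for the type of $b$. The presentation is {\em polynomial} if $\lambda=1$ and {\em exponential} otherwise.

Since $|\sigma^h(a)|\le\sum_{j<d}|\sigma_{h+j}(a)|$, the number $\lambda$ is the spectral radius of $M_\sigma$. So \eqref{spec} gives, for all $h$,
\begin{equation}\label{upper}
|\sigma^h(a)|\le s(h+1)^d\lambda^h.
\end{equation}

\begin{lemma}\label{letter}
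If $\lambda>1$, there are a letter $c_0$ and an integer $1\le m\le4d$ such that:
\begin{enumerate}
\item $c_0$ occurs at least twice in $\sigma^m(c_0)$;
\item $c_0$ has type $(\lambda,e)$ on all the classes contained in some residue class modulo $m$;
\item $c_0$ occurs at least $\lambda^h/s$ times in $\sigma^h(a)$, for all $h\ge2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the letters having type $(\lambda,e)$ on some class, choose $c_0$ in a lowest strongly connected component. The lengths of the blocks of this component satisfy a linear recursion with a forcing term $o(k^e\lambda^k)$. If the component had spectral radius less than $\lambda$, they would themselves be $o(k^e\lambda^k)$. So its spectral radius is $\lambda$, and it is not a cycle.

There are therefore two closed paths at $c_0$ of length at most $2d$, neither a prefix of the other. Concatenating them in both orders gives (1). Then $|\sigma_{k+m}(c_0)|\ge|\sigma_k(c_0)|$, which gives (2).

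The entries of a Perron vector of the component have ratios at most $L^d$. Hence $\sigma^j(c_0)$ contains at least $\lambda^j/s$ letters of the component, and each of them produces $c_0$ in fewer than $d$ steps. As $c_0$ occurs in $\sigma^d(a)$ and the words $\sigma^h(a)$ are prefixes of one another, (3) follows.
\end{proof}

\subsection{Periodic factors}

A letter is {\em bounded} on a class if its blocks have bounded length there. By Lemma \ref{growth}, its block is then a fixed small word for $k\ge d$.

Fix a class modulo $P_0$. For an unbounded letter $c$, let $c'$ be the first unbounded letter of $\sigma^{P_1}(c)$. The map $c\mapsto c'$ is the $d!$-th iterate of a map on at most $d$ letters, so it is idempotent. Thus $\sigma^{P_1}(c')$ begins with $wc'$, where $w$ consists of bounded letters. The fixed word $\eta=\sigma_k(w)$ is small. Indeed, each of the $P_1$ applications of $\sigma$ leaves fewer than $L$ letters on the left, and each of these is bounded on its own class.

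The presentation is {\em slow} if $\eta$ is non-empty for some class and some letter, either in this construction or in its mirror image. In that case, for the small number $\pi=|\eta|$, the block $\sigma_k(c')$ has a $\pi$-periodic prefix or suffix of length at least $(k-s)/P_1$.

If some unbounded letter $c$ has $\lambda_c=1$, the presentation is slow. To see this, take a lowest component of unbounded letters reachable from $c$ under $\sigma^{P_1}$. As the growth is polynomial, each image of a letter of this component contains exactly one unbounded letter. By idempotence the component is a single letter $c_1$. So $\sigma^{P_1}(c_1)=wc_1w'$ with $w,w'$ bounded, and their blocks are not both empty. In particular, polynomial presentations are slow.

Now fix $\pi\ge1$. Let $k_1$ be any integer such that
\begin{equation}\label{k1}
k_1\ge s\pi,\quad\text{or}\quad k_1\ge s\log(2\pi)\text{ and the presentation is not slow},
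\end{equation}
for a suitable small $s$.

\begin{lemma}\label{breaks}
Let $w$ be a factor of $\sigma^i(a)$ with $i$ small, and let $\xi$ be a word of length at most $\pi$. Let $k\ge k_1$ run through a class modulo $P$.
\begin{enumerate}
\item The blocks of unbounded letters are longer than $\pi$. The first $\pi$ and the last $\pi$ letters of $\sigma_k(w)$ do not depend on $k$. Neither does the existence of a break in $\sigma_k(w)\xi$.
\item Suppose $\sigma_k(w)\xi$ has a break. Let $F(k)$ be the number of letters on the left, or on the right, of its last break. Then for $k\ge k_1+P$,
\begin{equation}\label{form}
F(k)=F_0+|\sigma_{k-P}(w_1)|+\sum_{j\ge2,\ k-jP\ge k_1}|\sigma_{k-jP}(w_2)|,
\end{equation}
where $w_1,w_2$ are factors of $\sigma^s(a)$ and $|F_0|\le\pi+1+|\sigma_{k_1+s}(a)|$.
\end{enumerate}
The mirror statements hold for $\xi\sigma_k(w)$ and its first break.
\end{lemma}

\begin{proof}
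The first assertion follows from Lemma \ref{growth}, since all unbounded letters grow exponentially when the presentation is not slow. With the notation above, $\sigma_k(c)$ begins with a fixed word followed by $\sigma_{k-P_1}(c')$, and $\sigma_{k+P_1}(c')$ begins with $\eta\,\sigma_k(c')$. So the first $\pi$ letters are stable after $\pi$ steps if $\eta\ne\epsilon$. If $\eta=\epsilon$, they are stable as soon as $|\sigma_k(c')|>\pi$. The same holds on the right.

In a product of blocks of level $k$, call a break {\em inner} if it lies in the block of an unbounded letter, and {\em outer} otherwise. An outer break meets unbounded blocks only in their first or last $\pi$ letters. Hence the outer breaks, and their positions relative to the neighbouring cuts, do not depend on $k$.

Let $\mathcal B_k$ be the set of unbounded letters whose block of level $k$ has a break. Writing $\sigma_{k+P_1}(c)=\sigma_k(\sigma^{P_1}(c))$, we get $\mathcal B_{k+P_1}=O\cup\mathcal R\mathcal B_k$. Here $O$ is a fixed set, and $\mathcal R\mathcal B$ is the set of letters whose image under $\sigma^{P_1}$ contains a letter of $\mathcal B$. The zero pattern of $M_\sigma^{P_1}$ is idempotent, so $\mathcal R^2=\mathcal R$, and $\mathcal B_k$ is constant after two steps. This proves (1).

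For $c\in\mathcal B_k$, the last break of $\sigma_{k+P_1}(c)$ is either a fixed outer break, or the last break of the block of a fixed occurrence of a letter $c^*$ in $\sigma^{P_1}(c)$. Add a terminal state for the first alternative and iterate $d!$ times, so that the map $c\mapsto c^*$ becomes idempotent. Write $F_k(c)$ for the quantity considered in (2) for the word $\sigma_k(c)$. We obtain
$$F_k(c)=|\sigma_{k-P}(w_c)|+\text{constant}\quad\text{or}\quad F_k(c)=|\sigma_{k-P}(w_c)|+F_{k-P}(c^*),$$
where $w_c$ is a factor of $\sigma^P(c)$ and, in the second case, $c^{**}=c^*$. Unfolding gives \eqref{form} for letters. Finally, the last break of $\sigma_k(w)\xi$ is a fixed outer break or the last break of a fixed block, which gives \eqref{form} in general.
\end{proof}

By Lemma \ref{growth}, a function of the form \eqref{form} is non-decreasing on its class. If it is unbounded, it is strictly increasing.

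Write $\sigma^P(a)=aw'$. For $k\ge k_1$ divisible by $P$, the {\em segment of level $k$} is the factor of $x$ between the positions $|\sigma_k(a)|$ and $|\sigma_{k+2P}(a)|$.

\begin{lemma}\label{segments}
Suppose $w'$ contains a letter which is unbounded on the class of $0$. Then either every segment has a break, or $x$ has no break to the right of the position $|\sigma_{k_1+P}(a)|$.
\end{lemma}

\begin{proof}
The segments are the words $\sigma_k(w'\sigma^P(w'))$, and two consecutive segments overlap in $\sigma_{k+P}(w')$. Apply Lemma \ref{breaks}(1).
\end{proof}

A presentation is {\em proper} if it is exponential or if $x$ is not ultimately periodic. If $w'$ has only bounded letters, then $\lambda=1$ and $x=\sigma_P(a)\sigma_P(w')^\omega$. So Lemma \ref{segments} applies to all proper presentations.

\begin{coro}\label{proper}
In a small number of steps, one can replace a presentation by a proper presentation of the same sequence, with no more letters and with small images.
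\end{coro}

\begin{proof}
Suppose the presentation is polynomial and $x$ is ultimately periodic. We claim that $x=uv^\omega$ with $u,v$ small. This is clear if $w'$ has only bounded letters. Otherwise, as the presentation is slow, $x$ has arbitrarily long $\pi$-periodic factors for some small $\pi$. Being ultimately periodic, $x$ has finitely many breaks, and Lemma \ref{segments} proves the claim.

For each small $\pi$, the alternative of Lemma \ref{segments} can be read on a small prefix of $x$. So we can decide whether we are in this situation and compute $u,v$. We then use the substitution $a\mapsto ac$, $c\mapsto cc$, with $\phi(a)=u$ and $\phi(c)=v$.
\end{proof}

\section{Identities between blocks}\label{s:id}

In this section $\sigma$ and $\tau$ need not be prolongable. Identify the letters of $\Sigma$ with positive integers, and put $\langle w\rangle=\sum_iw_iz^i$. This polynomial or series determines $w$, and
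$$\langle ww'\rangle=\langle w\rangle+z^{|w|}\langle w'\rangle.$$

Fix $k_0,l_0\ge0$ and small integers $p,q\ge1$. Let $\ell_j$ be the row vector, indexed by $A\sqcup B$, of the lengths of the blocks $\sigma_{k_0+pj}(c)$ and $\tau_{l_0+qj}(c)$. Let $X_j$ be the column vector of the polynomials $\langle\cdot\rangle$ of the same blocks, followed by two fixed elements of $\Q(z)$. If $\Phi$ is a polynomial in variables $t_c$, $c\in A\sqcup B$, we write $\Phi(\ell)$ for its value at $t_c=z^{\ell_c}$. We consider two hypotheses.

\begin{itemize}
\item[(A)] The spectral radii of $M_\sigma$ and $M_\tau$ are at most $1$.
\item[(B)] We have $p+q\le2^{d^{O(1)}}\log L$. Moreover, for $\theta=l_0-qk_0/p$, the numbers $|\theta|$ and $\mu^{|\theta|}$ are small, where $\mu$ is the maximum of $1$ and the spectral radius of $M_\tau$.
\end{itemize}

\begin{prop}\label{persist}
Assume {\rm (A)} or {\rm (B)}, and let $\Phi$ be a row vector of polynomials over $\Q$ of small degree. There is a moderate $W$, depending only on the bounds in these hypotheses, such that if $\Phi(\ell_j)X_j=0$ for $j\le W$, then $\Phi(\ell_j)X_j=0$ for all $j$. The number $W$ is small under {\rm (A)}, and also under {\rm (B)} when $p+q\le2^{d^{O(1)}}$.
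\end{prop}

\begin{proof}
Discard the first $d$ values of $j$ and split the others modulo $N$. We may thus assume that $k_0,l_0\ge d$ and that $N$ divides $p$ and $q$. This does not change $\theta$. Corollary \ref{zeros} now applies to $j\mapsto\ell_j\gamma$ for every integer vector $\gamma$.

\smallskip
{\em Step 1. Reduction to a determinant.}
For an integer matrix $D$, let $\Phi\mapsto\Phi^D$ be the substitution $t^\gamma\mapsto t^{D\gamma}$, so that $\Phi^D(\ell)=\Phi(\ell D)$. Raising the level of $\sigma$ by one replaces $(\ell,X)$ by $(\ell D,J(\ell)X)$. Here $D=M_\sigma\oplus I$, and $J$ is a matrix of polynomials of degree at most $L$. The same holds for $\tau$, with $D=I\oplus M_\tau$.

Perform the $\sigma$-steps at the times $1/p,2/p,\dots$ and the $\tau$-steps at the times $1/q,2/q,\dots$, with $\sigma$ first in case of a tie. Let $(D_i,J_i)$, $i\ge0$, be the resulting sequence, which has period $p+q$. Put $G_i=D_0\cdots D_{i-1}$ and $G=G_{p+q}=M_\sigma^p\oplus M_\tau^q$. Define
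$$\Phi_0=\Phi,\qquad\Phi_{h+1}=\Phi_h^G\,J_{p+q-1}^{G_{p+q-1}}\cdots J_0^{G_0}.$$
Then $\Phi(\ell_{j+h})X_{j+h}=\Phi_h(\ell_j)X_j$.

Let $\mathcal K$ be the group of integer vectors $\gamma$ with $\ell_j\gamma=0$ for all $j\ge0$, and let $\Lambda=\Z^{A\sqcup B}/\mathcal K$. This group is torsion-free, and evaluation at $\ell_j$ is defined on $\Q[\Lambda]$. The matrix $G$ acts on $\Lambda$. It acts injectively, since an exponential polynomial vanishing for $j\ge1$ also vanishes at $0$. So it acts on the fraction field of $\Q[\Lambda]$.

Let $r\le d+2$ be least such that $\Phi_r$ lies in the span of $\Phi_0,\dots,\Phi_{r-1}$ over this field. By the recursion, every $\Phi_h$ lies in this span. If $r=0$ we are done. Otherwise let $\Delta\in\Q[\Lambda]$ be a non-zero minor of order $r$ of these $r$ rows. By Cramer's rule, each $\Delta\Phi_h$ is a $\Q[\Lambda]$-linear combination of them. So if $\Delta(\ell_j)\ne0$ and our identity holds at $j,\dots,j+r-1$, it holds at all later indices. It remains to find $j$ of the announced size with $\Delta(\ell_j)\ne0$.

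Put $n=(r-1)(p+q)$. We compute $\Phi_0\wedge\dots\wedge\Phi_{r-1}$, up to sign, as follows. Start with $\Phi^{G_n}$. For $i=n-1,\dots,0$, multiply by the appropriate exterior power of $J_i^{G_i}$ and then, if $p+q$ divides $i$, take the exterior product with $\Phi^{G_i}$. This shows that
\begin{equation}\label{abp}
\Delta=A_n^{G_n}\cdots A_1^{G_1}A_0^{G_0},
\end{equation}
where the $A_i$ are polynomial matrices of size at most $2^{d+2}$. All their exponents belong to a set $\mathcal D$ of vectors with small entries. The cardinality of $\mathcal D$ is small.

Under (A), the norms of the $G_i$, $i\le n$, are small by \eqref{spec}. So $\Delta$ has a small number of monomials. By Corollary \ref{zeros}, $\ell_j$ separates their exponents for all but a small number of $j$, and we are done. From now on we assume (B).

\smallskip
{\em Step 2. There are few carries.}
A {\em carry at $i$} is an element of $\Lambda$ which can be written
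$$\sum_{h<i}G_h\varepsilon_h=-\sum_{i\le h\le n}G_h\varepsilon_h,\qquad\varepsilon_h\in\mathcal D-\mathcal D .$$
We claim that the number of carries at $i$ is small.

The right-hand side is $G_i\kappa$, where $\kappa=-\sum_{h\ge i}D_i\cdots D_{h-1}\varepsilon_h$ is an integer vector. Let $\mathcal V$ be the rational space spanned by the row vectors $\ell_jG_i$, $j\ge0$. The carry is determined by the values of the elements of $\mathcal V$ on $\kappa$.

Let $\Pi^+$ be the spectral projector of $G$ for the eigenvalues of modulus greater than $1$. Put
$$\kappa'=(1-\Pi^+)\kappa+\sum_{h<i}(D_h\cdots D_{i-1})^{-1}\Pi^+\varepsilon_h,$$
the inverses being taken on the image of $\Pi^+$. By \eqref{spec}, $\kappa'$ has small norm. Since $\Pi^+$ is a polynomial in $G$,
$$G_i(\kappa-\kappa')=\Pi^+\Big(G_i\kappa-\sum_{h<i}G_h\varepsilon_h\Big)\in\mathcal K\otimes\mathbb C .$$
Thus the elements of $\mathcal V$ take the same values on $\kappa$ and $\kappa'$. The claim follows if $\mathcal V$ has a basis of integer vectors with small entries, because their values on $\kappa$ are then small integers.

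To find this basis, write $\ell_0G_i=\ell(M_\sigma^k\oplus M_\tau^l)$, where $\ell$ is the vector of the lengths at level $0$. Let $T$ be $k_0/p$ plus the time of the step $D_{i-1}$ (or $k_0/p$ if $i=0$). The numbers $\theta_1=k-pT$ and $\theta_2=l-qT$ are rational with denominators dividing $pq$. They satisfy $|\theta_1|\le1$ and $|\theta_2|\le|\theta|+1$.

Let $\cN_\sigma$ and $\cN_\tau$ be the sums of the matrices $\cN_\alpha$ for $M_\sigma$ and $M_\tau$, and let $\cN=p\cN_\sigma\oplus q\cN_\tau$. The space $\mathcal V\otimes\mathbb C$ is spanned by the vectors $\omega_\beta\cN^h$, $h<d$, where $\omega_\beta$ is the component of $\ell_0G_i$ along a non-zero eigenvalue $\beta$ of $G$. We may replace $\omega_\beta$ by $\beta^{-T}\omega_\beta\exp(-T\cN)$. By \eqref{spec}, this vector is
$$\sum_{\alpha^p=\beta}\zeta_\alpha\alpha^{\theta_1}\ell\,\Pi_\alpha\exp(\theta_1\cN_\sigma)+\sum_{\alpha'^q=\beta}\zeta_{\alpha'}\alpha'^{\theta_2}\ell\,\Pi_{\alpha'}\exp(\theta_2\cN_\tau),$$
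where $\alpha$ and $\alpha'$ run over eigenvalues of $M_\sigma$ and $M_\tau$, and the $\zeta$ are roots of unity. We have $H(\alpha^{\theta_1})\le L$ and $H(\alpha'^{\theta_2})\le\mu^{|\theta|+1}$. So $\mathcal V\otimes\mathbb C$ has a basis whose entries have small height, and its Pl\"ucker point has small height. As $\mathcal V$ is rational, its coprime integer Pl\"ucker coordinates are small. Cramer's rule gives a basis whose non-zero entries are among these coordinates, up to sign. This proves the claim.

\smallskip
{\em Step 3. A bound on ranks.}
For $I\subset\{0,\dots,n\}$, let $\Lambda_I\subset\Lambda$ be the set of sums $\sum_{i\in I}G_i\delta_i$ with $\delta_i\in\mathcal D$. When $I$ is an interval and $\gamma\in\Lambda_I$, define a function $\chi_\gamma$ on $\Lambda_{I^c}$ by
$$\chi_\gamma(\gamma')=[t^{\gamma+\gamma'}]\Delta .$$
We claim that these functions span a space of dimension at most $R$, for some small $R\ge\#\mathcal D$.

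Split \eqref{abp} as $\Delta_+\Delta_I\Delta_-$, according to the indices above, in and below $I$. For each $\gamma'$, fix a corresponding decomposition $\gamma'=\gamma'_++\gamma'_-$. Then
$$\chi_\gamma(\gamma')=\sum_{\kappa_1,\kappa_2\in\Lambda}[t^{\gamma'_+-\kappa_2}]\Delta_+\cdot[t^{\gamma-\kappa_1+\kappa_2}]\Delta_I\cdot[t^{\gamma'_-+\kappa_1}]\Delta_- .$$
In a non-zero term, $\kappa_1$ and $\kappa_2$ are carries at the two ends of $I$. Only the middle factor depends on $\gamma$. So the claim follows from Step 2.

\smallskip
{\em Step 4. Isolating a monomial.}
Given $j$, call $\ell_j\gamma$ the {\em weight} of $\gamma\in\Lambda$. Let $B_I(j)$ be the set of $\gamma\in\Lambda_I$ such that $\chi_\gamma$ is not in the span of the functions attached to the strictly lighter elements of $\Lambda_I$. We use three facts.

\begin{itemize}
\item[(i)] If $B_I(j)\subset E\subset\Lambda_I$, then $B_I(j)$ is determined by $E$ and by the order of the weights on $E$. Indeed, by induction on the weight, the elements of $B_I(j)$ below a given weight yield the same span as all the elements of $\Lambda_I$ below that weight.
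\item[(ii)] If the weights on $B_I(j)$ are distinct, then $\#B_I(j)\le R$, since the corresponding functions are linearly independent.
\item[(iii)] If $I$ is the union of two adjacent intervals $I'$ and $I''$, then $B_I(j)\subset B_{I'}(j)+B_{I''}(j)$. Indeed, let $\gamma=\gamma_1+\gamma_2$ with $\gamma_1\in\Lambda_{I'}$ and $\gamma_2\in\Lambda_{I''}$. An expression of $\chi_{\gamma_1}$ by lighter elements, restricted to $\gamma_2+\Lambda_{I^c}$, expresses $\chi_\gamma$ by lighter elements. The same holds for $\gamma_2$.
\end{itemize}

We start from the partition of $\{0,\dots,n\}$ into singletons and merge adjacent intervals in pairs. This takes $1+\lceil\log(n+1)\rceil$ stages. At each stage we have a set $\mathcal T$ of values of $j$ and, for each interval $I$, a set $E_I\subset\Lambda_I$ of size at most $R^2$ which contains $B_I(j)$ for all $j\in\mathcal T$. Initially $E_I=\Lambda_I$.

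The differences of two elements of the same $E_I$ give at most $n'=(n+1)R^4$ linear forms in $\ell_j$. These forms have at most $(2n'+1)^d$ sign patterns, zero counting as a sign. Replace $\mathcal T$ by its largest subset with a common pattern. If more than $Z$ values remain, Corollary \ref{zeros} shows that the weights on each $E_I$ are distinct. By (i) and (ii), $B_I(j)$ is then independent of $j\in\mathcal T$ and has at most $R$ elements. By (iii) we can go to the next stage.

So it suffices to start with the first
$$(Z+1)(2n'+1)^{d(1+\lceil\log(n+1)\rceil)}$$
values of $j$. This number is moderate under (B), and small if $p+q\le2^{d^{O(1)}}$. At the last stage $I^c$ is empty, and $B_I(j)$ is the set of lightest exponents of $\Delta$. Their weights are distinct, so there is only one. Hence $\Delta(\ell_j)\ne0$.
\end{proof}

\begin{coro}\label{words}
Assume {\rm (A)} or {\rm (B)}, and let $u,u',v,v'$ be small words. For $k=k_0+pj$ and $l=l_0+qj$, consider one of the equalities
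$$\sigma_k(u)=\tau_l(v),\qquad\sigma_k(u)\xi^\omega=\tau_l(v)\xi'^\omega,\qquad\sigma_k(u)\sigma_k(u')^\omega=\tau_l(v)\tau_l(v')^\omega .$$
Here $\xi,\xi'$ are fixed words of any length, and all repeated words are non-empty. If the equality holds for $j\le W$, it holds for all $j$.
\end{coro}

\begin{proof}
Apply $\langle\cdot\rangle$. In the second case, take $\langle\xi^\omega\rangle$ and $\langle\xi'^\omega\rangle$ as the fixed entries of $X_j$. In the third case, multiply by $(1-z^{|\sigma_k(u')|})(1-z^{|\tau_l(v')|})$.
\end{proof}

\section{HD$0$L $\omega$-equivalence problem}\label{s:eq}

In this section, up to the proof of Theorem \ref{main}, both presentations are proper. Whenever $\pi$ and $k_1$ are used, $k_1$ is moderate and satisfies \eqref{k1} for both presentations. If one of the presentations is slow, $\pi$ and $k_1$ are small.

\subsection{Linking the levels of the two presentations}

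A {\em position sequence} for $\sigma$ is a sequence $(S_k)$, indexed by a class modulo $P$, which has the form \eqref{form} and satisfies
$$|\sigma_{k-s}(a)|\le S_k\le|\sigma_{k+s}(a)|$$
for large $k$. If $\lambda>1$, an example is $|\sigma_k(w)|$, where $w$ is a small factor of $\sigma^s(a)$ containing a letter of type $(\lambda,e)$ on the class. For this example no $k_1$ is needed.

\begin{lemma}\label{link}
Let $(S_k)$ and $(S'_l)$ be position sequences for $\sigma$ and $\tau$, and let $Y$ be small. Suppose that $S_k=S'_l$ and $|\sigma_k(a)|\asymp|\tau_l(b)|$ for $NZ+1$ pairs $(k,l)$ of large levels lying in a square of side $Y$. Then for one of these pairs $(k_0,l_0)$ and some small positive multiples $p,q$ of $P$,
$$S_{k_0+pj}=S'_{l_0+qj}\quad\text{for all }j\ge0 .$$
Moreover $\lambda^p=\mu^q$, and {\rm (A)} or {\rm (B)} holds.
\end{lemma}

\begin{proof}
We first show that for large $k$, and multiples $i$ of $P$ with $0<i\le Y$,
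\begin{equation}\label{slope}
\ln(S_{k+i}/S_k)=\nu i\,(1+O(sY/k)),
\end{equation}
where $\nu>0$ does not depend on $i$.

If $\lambda=1$, then $S_k$ is a non-constant polynomial whose coefficients have small height. So \eqref{slope} holds with $\nu=\deg S/k$.

If $\lambda>1$, then $S_k\ge2^{-s}\lambda^k$, and \eqref{form} writes $S_k-F_0$ as a sum of at most $kL^s$ lengths of blocks. Remove $F_0$, the blocks of level less than $k/2$, and the blocks with $\lambda_c<\lambda$. By Lemma \ref{growth}, this removes a proportion at most $1/k$ of $S_k$ when $k$ is large. The same is true for $S_{k+i}$, with $k/2+i$ in place of $k/2$. The remaining terms of the two sums correspond to each other, with ratios $\lambda^i(1+O(sY/k))$. So \eqref{slope} holds with $\nu=\ln\lambda$.

By \eqref{slope}, the given pairs increase in both coordinates. Write them $(k+i,l+i')$, where $(k,l)$ is the first one. For $i>0$, all the fractions $i'/i$ equal $(\nu/\nu')(1+O(sY/\min(k,l)))$. Their numerators and denominators are at most $Y$ and the levels are large, so they are equal. Thus $(i,i')$ is always a multiple of $(Pp_0,Pq_0)$, with $p_0,q_0$ coprime and at most $Y$.

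Put $(p,q)=NP(p_0,q_0)$. More than $Z$ of our pairs have the form $(k_0+pj,l_0+qj)$, for a suitable pair $(k_0,l_0)$ among them. By \eqref{form} and \eqref{spec}, Corollary \ref{zeros} applies to $S_{k_0+pj}-S'_{l_0+qj}$, which is therefore identically zero. Comparing orders of growth gives $\lambda^p=\mu^q$ and $e=e'$.

If $\lambda=1$, then (A) holds. Otherwise $\lambda=\vartheta^{q_0}$ and $\mu=\vartheta^{p_0}$, where $\vartheta>1$ is an algebraic integer of $\Q(\lambda,\mu)$. Since $H(\lambda),H(\mu)\le L$, Theorem \ref{cited}(2) gives $p_0,q_0\le d^{O(1)}\log L$. Next, $k_0^e\lambda^{k_0}\asymp l_0^e\mu^{l_0}$. Taking logarithms gives $k_0\asymp l_0$, and then $\mu^\theta=\mu^{l_0}/\lambda^{k_0}\asymp1$. As $\mu\ge2^{1/d}$, (B) holds.
\end{proof}

We shall obtain the square from the following remark. Let $n\ge K/s$ pairs increase in both coordinates inside $[0,sK]^2$, with $K$ large. Then $NZ+1$ consecutive pairs lie in a square whose side is small and bounded independently of $K$.

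\subsection{Sequences with long periodic factors}

\begin{prop}\label{runs}
Suppose there are a letter $c$ and a class such that, for $k\ge k_1$, the block $\sigma_k(c)$ has a $\pi$-periodic prefix of length at least $2\pi$ and tending to infinity, or a suffix with these properties. Let $K$ be large. If $\sigma_K(a)$ is a prefix of $y$ and $|\sigma_K(a)|\le|\tau_{sK}(b)|$, then $x=y$.
\end{prop}

\begin{proof}
Suppose first that $x$ has finitely many breaks. Since $\sigma$ is proper, it is exponential, and so is $\tau$ by the inequality on lengths. By Lemma \ref{segments}, $x$ has no break to the right of $|\sigma_{k_1+P}(a)|$. As $K$ is large, a whole segment of $y$ lies between this position and $|\sigma_K(a)|$. It has no break, so $y$ has no break from this segment on. Hence $x=y$.

Suppose now that every segment of $x$ has a break. A {\em run} is a maximal $\pi$-periodic factor $x[S,E)$ with $S\ge1$ and $E-S\ge2\pi$. Its {\em frame} is $x[S-1,E+1)$. A run is {\em new} if its frame does not occur earlier in $x$. Every occurrence of a frame determines a run, and distinct runs overlap in fewer than $\pi$ letters.

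\smallskip
{\em Step 1. There are many new runs.}
We treat the case of prefixes. For suffixes, use the cut following $c$ and exchange the two sides.

Let $uc$ be a prefix of $\sigma^d(a)$. The word $u$ is non-empty, since $x$ has a break. Write $\sigma^{d+3P}(a)=uw$, and let $\xi$ be the first $\pi$ letters of $\sigma_k(c)$. For $k\ge k_1+3P$, each of $\sigma_k(u)$ and $\sigma_k(w)$ contains a segment. The run containing the periodic prefix of $\sigma_k(c)$ is delimited by the last break of $\sigma_k(u)\xi$ and the first break of $\sigma_k(w)$.

By Lemma \ref{breaks}, its length is a constant plus two functions of the form \eqref{form}. This length is unbounded, so it is strictly increasing on a class modulo $P$. Passing to first occurrences, we get at least $K/s$ new runs whose frames lie in $\sigma_{\lfloor K/2\rfloor}(a)$. They are also new runs of $y$.

\smallskip
{\em Step 2. The address of a new run.}
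A new frame contained in a single block of level $0$ lies in $\sigma_d(a)$. We discard the small number of such runs. For any other new run, its {\em level} is the largest $k$ such that its frame is not contained in one block of level $k$.

The frame is contained in a block of level $k+1$. As the run is new, this block comes from the first occurrence of its letter in $U$. So there is a non-empty prefix $u$ of $\sigma^{d+1}(a)$ with
\begin{equation}\label{address}
S\le|\sigma_k(u)|\le E<|\sigma_{k+d+1}(a)| .
\end{equation}
The run contains the $\pi$ letters on one side of this cut. Call this word $\xi$. The {\em address} of the run consists of $u$, this side, and the class of $k$ modulo $P$. The number of addresses is small, and a run is determined by its address and its level.

Fix an address. By Lemma \ref{breaks}, $\xi$ is the same for all large $k$ in the class. Let $S_k-1$ be the position of the last break of $\sigma_k(u)\xi$. For every large $k$ in the class,
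\begin{equation}\label{approx}
\sigma_k(u)\xi^\omega=x[0,S_k)\,x[S_k,S_k+\pi)^\omega .
\end{equation}
For a run with this address and of level $k$, we have $S=S_k$. Every segment has a break, so $|\sigma_{k-3P}(a)|\le S_k\le|\sigma_{k+d+1}(a)|$. Thus $(S_k)$ is a position sequence.

\smallskip
{\em Step 3. Conclusion.}
Our runs also have levels $l$ and addresses for $\tau$. By \eqref{address}, $k\le K/2$ and $l\le sK$. Each level of either presentation carries a small number of runs. So for a suitable small $s'$, at least half of our runs have both levels greater than $K/s'$. In particular $y$ has a break far to the right, and by Lemma \ref{segments} all its segments have breaks. Step 2 therefore applies to $y$ and yields words $v,\xi'$ and position sequences $(S'_l)$.

At least $K/s$ of these runs share both addresses. They have distinct starting points, so their pairs $(k,l)$ increase in both coordinates. They satisfy $S_k=S'_l$, and $|\sigma_k(a)|\asymp|\tau_l(b)|$ by \eqref{address}. Lemma \ref{link} gives $k_0,l_0,p,q$ such that $S_k=S'_l$ whenever $k=k_0+pj$ and $l=l_0+qj$.

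The number $W$ of Corollary \ref{words} is bounded independently of $K$. So for $j\le W$ we have $S_k+\pi\le|\sigma_K(a)|$, and \eqref{approx} gives
$$\sigma_k(u)\xi^\omega=\tau_l(v)\xi'^\omega .$$
By Corollary \ref{words} this holds for all $j$. By \eqref{approx} again, $x$ and $y$ agree on their first $S_k$ letters, and $S_k\to\infty$.
\end{proof}

\subsection{The general case}

\begin{theo}\label{levels}
There is a moderate $K$ such that, for proper presentations, the following are equivalent:
\begin{enumerate}
\item $x=y$;
\item one of the words $\sigma_K(a)$ and $\tau_K(b)$ is a prefix of the other.
\end{enumerate}
\end{theo}

\begin{proof}
Assume (2). If one presentation is polynomial, name the presentations so that $|\sigma_K(a)|\le|\tau_K(b)|$. As $K$ is large, $\sigma$ is polynomial. It is therefore slow, and Proposition \ref{runs} applies.

Suppose that both presentations are exponential. Then $|\sigma_k(a)|\le|\tau_{sk}(b)|$ and $|\tau_k(b)|\le|\sigma_{sk}(a)|$ for large $k$. After dividing $K$ by a small number, we may assume that $\sigma_K(a)$ and $\tau_K(b)$ are common prefixes of $x$ and $y$. If either presentation is slow, Proposition \ref{runs} applies. So suppose that neither is slow.

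We shall choose a large $K_1$, and then $K$ large in terms of $K_1$. Take $c_0$, $m$ and the residue class modulo $m$ from Lemma \ref{letter}. From now on $k$ belongs to this residue class. Write
$$\sigma^m(c_0)=w_1\,r\,c_0\,w_2,$$
where $r$ begins with $c_0$, and consider the equality
\begin{equation}\label{per}
\sigma_{k+m}(r)^\omega=\sigma_k(w_1)\,\sigma_k(r)^\omega .
\end{equation}
Apply Corollary \ref{words} to two copies of $\sigma$, with $p=q=m$ and $\theta=0$. It gives a small $W_0$ such that, if \eqref{per} holds for $W_0+1$ consecutive large levels of the residue class, it holds for all later ones.

\smallskip
{\em Case 1: this happens at levels at most $K_1$.}
From then on, the sequences $\sigma_k(r)^\omega$ all have the same least period $\pi\le L^{K_1+s}$. So the blocks $\sigma_k(c_0)$ are $\pi$-periodic, and their length at least doubles at each step. Neither presentation is slow, so there is a moderate $k_1$ satisfying \eqref{k1}. Proposition \ref{runs} gives $x=y$.

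\smallskip
{\em Case 2: this does not happen.}
We first observe that \eqref{per} holds if $\sigma_{k+2m}(c_0)$ has a period $\pi\le|\sigma_k(c_0)|$. Indeed, its factor $\sigma_{k+m}(rc_0)$ extends to a $\pi$-periodic sequence $\Xi$. The word $\sigma_{k+m}(c_0)$ occurs in $\Xi$ at the positions $0$ and $|\sigma_{k+m}(r)|$, so $\Xi=\sigma_{k+m}(r)^\omega$. The word $\sigma_k(c_0)$ occurs in $\Xi$ at the positions $|\sigma_k(w_1)|$ and $|\sigma_k(w_1r)|$, so $\Xi=\sigma_k(w_1)\sigma_k(r)^\omega$.

Since $|\sigma_{k+2m}(c_0)|\asymp|\sigma_k(c_0)|$, there is a small $Q\ge1$ with the following property. For at least $K_1/s$ levels $k\in[K_1/4,K_1/2]$, the word $w=\sigma_k(c_0)$ has no period less than or equal to $|w|/Q$. Fix such a level.

Let $2d\le h\le k$, to be chosen. Let $T=|\sigma_{k+h}(a)|$, and let $n_\sigma$ be the number of occurrences of $c_0$ in $\sigma^h(a)$. By Lemmas \ref{growth} and \ref{letter},
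$$n_\sigma|w|\ge T/s_1$$
for a small $s_1$ independent of $h$ and $k$.

Let $l'$ be least with $|\tau_{l'}(b)|\ge T$. The blocks of level $l=l'-h'$ of $\tau$ have length at most $s\mu^{-h'}T$. Choose $h'$, independent of $h$ and $k$ and with $\mu^{h'}$ small, so that this is at most $T/(4dQs_1)$. By \eqref{upper}, $n_\tau=|\tau^{h'}(b)|$ is small. Finally choose $h$, with $\lambda^h$ small, so that $n_\sigma\ge4(n_\tau+1)$. Then $\sigma^h(a)$ is small, and
$$|w|\asymp|\sigma_k(a)|\asymp T\asymp|\tau_l(b)| .$$

The common prefix of length $T$ contains $n_\sigma$ disjoint blocks equal to $w$. It is covered by $n_\tau$ blocks of level $l$ of $\tau$. Each of their $n_\tau+1$ cuts is at distance less than $|w|$ from the starting points of at most two of these copies of $w$. So at least $n_\sigma/2$ copies start at distance at least $|w|$ from all these cuts. Each of them lies inside a block $\tau_l(c)$.

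Two occurrences of $w$ in the same word are more than $|w|/Q$ apart. So the number of possible pairs (letter $c$, position of $w$ in $\tau_l(c)$) is at most
$$d\cdot\frac{T}{4dQs_1}\cdot\frac{Q}{|w|}\le\frac{n_\sigma}4 .$$
Hence two copies give the same pair. This means that $\sigma^h(a)$ has prefixes $uc_0$ and $uu'c_0$, and $\tau^{h'}(b)$ has prefixes $vc$ and $vv'c$, with $u',v'$ non-empty and
\begin{equation}\label{loop}
|\sigma_k(u')|=|\tau_l(v')|,\qquad|w|\le|\sigma_k(u)|-|\tau_l(v)|\le|\tau_l(c)|-|w| .
\end{equation}

Now let $k$ vary. At least $K_1/s$ of our levels give the same $u,u',v,v',c$, and the same classes of $k$ and $l$ modulo $P$. The word $u'$ begins with $c_0$, and $v'$ begins with $c$. Since $|\tau_l(c)|\asymp|\tau_l(b)|$ at a large level, $c$ has type $(\mu,e')$ on the class. So $|\sigma_k(u')|$ and $|\tau_l(v')|$ are position sequences.

Lemma \ref{link} gives $k_0,l_0,p,q$, with $\lambda^p=\mu^q$, such that \eqref{loop} holds at $(k_0,l_0)$ and the equality in \eqref{loop} holds at all $(k,l)=(k_0+pj,l_0+qj)$. The number $W$ of Corollary \ref{words} is bounded independently of $K_1$.

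Let $j\le W$. The word $u$ begins with $a$, and $v$ is empty or begins with $b$. By Lemma \ref{growth}, each of $|\sigma_k(u)|$, $|\tau_l(v)|$ and $|\tau_l(c)|$ is its value at $j=0$ multiplied by $\lambda^{pj}(1+O(sW/K_1))$. The values at $j=0$ are at most $s|\sigma_{k_0}(c_0)|$. So for $K_1$ large, the margins in \eqref{loop} give
$$0\le|\sigma_k(u)|-|\tau_l(v)|\le|\tau_l(c)| .$$
Let $\zeta$ be the prefix of $\tau_l(c)$ of this length. As $\sigma_k(uu')$ is a common prefix of $x$ and $y$, we have $\sigma_k(u)=\tau_l(v)\zeta$ and $\sigma_k(uu')=\tau_l(vv')\zeta$. Thus $\zeta\sigma_k(u')=\tau_l(v')\zeta$, and
$$\sigma_k(u)\sigma_k(u')^\omega=\tau_l(v)\tau_l(v')^\omega .$$
By Corollary \ref{words} this holds for all $j$. So the prefixes $\sigma_k(u)$ of $x$ and $\tau_l(vv')$ of $y$ are always prefixes of a common sequence. Their lengths tend to infinity, hence $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
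By Corollary \ref{proper} we may assume that both presentations are proper. This replaces $L$ by a small number, which only changes $C$. Let $K'$ be the level given by Theorem \ref{levels}. The words $\sigma_{K'}(a)$ and $\tau_{K'}(b)$ have length at most $L^{K'+1}$, which proves (1).

These two words have straight-line programs of size $O(K'dL)$, with one variable for each letter and each level. Compute their lengths and cut the longer word to the length of the shorter one. Equality of two words given by straight-line programs is decidable in polynomial time \cite{Pl}. This proves (2).
\end{proof}

\section{More on sequences sharing a long prefix}

The factor $\log\log L$ disappears in two natural situations. The second one is a finite form of the substitutive Cobham theorem of Durand \cite{D11}.

\begin{coro}
For proper presentations, Theorem \ref{levels} holds with $K=L^{d^{O(1)}}$ in each of the following cases:
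\begin{enumerate}
\item $\lambda=\mu$;
\item $\lambda$ and $\mu$ are greater than $1$ and multiplicatively independent.
\end{enumerate}
In the second case, if one of $\sigma_K(a)$ and $\tau_K(b)$ is a prefix of the other, then $x=y$ is ultimately periodic.
\end{coro}

\begin{proof}
All the thresholds in Section \ref{s:eq} are small provided that $W$ is. In the first case, either (A) holds or $p_0=q_0=1$ in Lemma \ref{link}, so $W$ is small. In the second case the conclusion $\lambda^p=\mu^q$ of Lemma \ref{link} is impossible. The proof can then end only in the first paragraph of the proof of Proposition \ref{runs}, where $x$ has finitely many breaks.
\end{proof}

Corollary \ref{words} with $p=q=1$ and $k_0=l_0=0$ also gives a bound for the equivalence of HD$0$L sequences of finite words. For D$0$L sequences over fixed alphabets, a polynomial-time algorithm is due to Ruohonen \cite{Ru}.

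\begin{coro}
Let $u,v$ be words of length at most $L$. If $\phi\sigma^k(u)=\psi\tau^k(v)$ for all $k\le L^{d^{C}}$, where $C$ is a suitable absolute constant, then this equality holds for all $k$.
\end{coro}

We have no matching lower bound. We do not know whether the first difference of two morphic sequences can really be doubly exponential in the size of their presentations, nor whether their equality can be decided in polynomial time.

\end{document}
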